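\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\setlist[enumerate]{itemsep=0pt,topsep=2pt}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
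\newcommand{\cA}{\mathcal A}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dlog}{d\!\log}
\newcommand{\ii}{\mathrm i}
\newcommand{\wt}{\widetilde}

\title{From Hodges' Formula to the MHV Gravituhedron\\ and Curve Counts on Toric Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a positive geometry, in the sense of Brown and Dupont, for the MHV gravity amplitude with any number of particles.
It is the space of rational curves on a toric surface whose boundary values are all positive, and we call it the \emph{MHV gravituhedron}.
The Hodges matrix is the Jacobian matrix of the logarithms of these boundary values.
Hence the amplitude is a single $\dlog$ form, its residues factorize, and the MHV gravity divisor is the locus of cuspidal curves.
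The gravituhedron is a branched cover of an orthant, and we prove that its number of sheets is the single-minus graviton amplitude of Guevara, Lupsasca, Skinner, Strominger and Weil.
This identifies that amplitude, in every kinematic chamber, with a logarithmic Gromov--Witten invariant and gives a positive formula for it.
The single-minus gluon amplitude is the corresponding signed count of real curves.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The amplituhedron program describes gluon amplitudes as canonical forms of spaces defined by positivity \cite{AT14,ABL17}.
Its first instance is the maximally helicity violating (MHV) amplitude, which is the canonical form of the positive Grassmannian $\operatorname{Gr}_{>0}(2,n)$.
To our knowledge, no such space has been found for gravitons, even in the MHV sector.
The missing object is called the \emph{gravituhedron} \cite{Trn21}, and the search for it motivates \cite{PT23,KOPTZ24,KVY26}.
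The obstacle usually named is that gravity amplitudes have singularities which are not logarithmic.
In the first part of this article we construct a gravituhedron for all MHV amplitudes.
In the second part we show that the same geometry computes the recently discovered single-minus amplitudes \cite{GLSSW26a,GLSSW26b}.

\medskip

We begin with the reduced MHV gravity amplitude $\wt M_n$, which is given by Hodges' determinant \cite{Hod12}.
Koefler, Ventura and Yu \cite{KVY26} realize it as the determinant of a symmetric map of vector bundles on a flag variety, and they call its zero locus the \emph{MHV gravity divisor}.
We will trace the Hodges matrix itself back to a moduli problem.

Let $n=m+1\geq4$.
Using Lorentz transformations and little group scalings, we bring the spinors into the form
\begin{equation}\label{eq:chart}
\lambda_i=(1,x_i),\quad \wt\lambda_i=v_i\quad(1\leq i\leq m),\qquad
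\lambda_n=(0,1),\quad \wt\lambda_n=-\sum_{i=1}^m x_iv_i .
\end{equation}
Momentum conservation then says that $v_1+\dots+v_m=0$.
Write $[u,w]=\det(u,w)$, and put $p_{ij}=x_j-x_i$, $q_{ij}=[v_i,v_j]$ and $v_I=\sum_{i\in I}v_i$.
We call $v$ \emph{generic} if $[v_I,v_J]\neq0$ for all disjoint nonempty $I,J\subset[m]$ with $I\cup J\neq[m]$.

The main idea is to use the $x_i$ as coordinates and the $v_i$ as \emph{exponents}.
For $v_i\in\Z^2$, consider the rational curves
\[
f(t)=\tau\prod_{j=1}^m(x_j-t)^{v_j}\qquad\text{in the torus } T=(\C^\times)^2,\qquad \tau\in T.
\]
Up to reparametrization they form a variety $\cM_v\cong M_{0,m}\times T$.
At $t=x_i$ the curve meets the boundary of a toric surface.
The point of contact is recorded by a \emph{boundary value} $b_i$, which is $\prod_{j\neq i}p_{ij}^{\,q_{ij}}$ times a sign and a monomial in $\tau$; see Definition \ref{def:boundary}.
The boundary values give a morphism
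\[
\ev=(b_1,\dots,b_m):\cM_v\longrightarrow\TT\coloneqq\{b\in(\C^\times)^m\mid b_1\cdots b_m=1\}.
\]
We define the \emph{MHV gravituhedron} as
\[
\cG_v\coloneqq\{f\in\cM_v\mid b_i(f)\in\R_{>0}\text{ for all }i\}.
\]
This definition involves no ordering of the particles and no formula for the amplitude.
Let $\omega_T=\dlog\tau_1\wedge\dlog\tau_2$.
Our first main result reads as follows.

\begin{theorem}[The MHV gravituhedron]\label{thm:main}
Let $n=m+1\geq4$, and let $v$ be generic and integral.
\begin{enumerate}[label=(\roman*)]
\item The expression $\Omega_v\coloneqq \wt M_n\,dx_1\cdots dx_m/\operatorname{vol}\operatorname{SL}_2$ is a well-defined form on $M_{0,m}$, and
\[
\omega_T\wedge\Omega_v=\dlog b_1\wedge\dlog b_3\wedge\dots\wedge\dlog b_m .
\]
\item The morphism $\ev$ is finite, so $\cG_v$ is a branched cover of the positive orthant $\TT_{>0}$.
It is a Borel--Moore cycle with multiplicity one, and its canonical form is $\omega_T\wedge\Omega_v$.
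\item Along the boundary divisor $D_I\subset\overline M_{0,m}$ we have
\[
\Res_{D_I}\Omega_v=\pm\,\Omega_{v'}\wedge\Omega_{v''},\qquad
v'=\big((v_i)_{i\in I},-v_I\big),\quad v''=\big(v_I,(v_j)_{j\notin I}\big).
\]
\item The gravity divisor $\{\wt M_n=0\}$ is the ramification divisor of $\ev$.
It consists of the curves $f$ with a cusp, that is, those which are not immersions.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:scope}
Canonical forms are meant in the sense of Brown and Dupont \cite{BD25}.
Their theory allows semialgebraic cycles containing non-real points, and corner residues other than $\pm1$. Both occur here.
The region $\cG_v$ needs integral $v$.
This determines the amplitude for all $v$, because $\wt M_n$ is a polynomial in $v$.
Our construction concerns the MHV sector only, and a gravituhedron for the higher sectors remains open.
\end{remark}

\medskip

Our second object is the \emph{single-minus} tree amplitude, with one graviton of negative helicity and $m-1$ of positive helicity.
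It vanishes at generic kinematics.
Guevara, Lupsasca, Skinner, Strominger and Weil \cite{GLSSW26b} found that in signature $(2,2)$ it is a nonzero distribution, supported where all the $\lambda_i$ are proportional.
They derived a recursion for it, solved the recursion by a sum over trees, and simplified the answer to a product in a restricted decay region.

Take real spinors $\lambda_i=(1,x_i)$ and $\wt\lambda_i=v_i$ for $1\leq i\leq m$, with $\sum v_i=0$.
We denote the single-minus amplitude by $\cA^{\mathrm{GR}}_v(x)$; its definition by Feynman diagrams is recalled in \eqref{eq:feynman}.
Theorem \ref{thm:main} says that the MHV amplitude is the \emph{Jacobian} of $\ev$.
Our second main result says that the single-minus amplitude is its \emph{degree}.

\begin{theorem}[Single-minus gravitons count curves]\label{thm:single}
For every $m\geq3$ and every generic real $v$,
\[
\cA^{\mathrm{GR}}_v(x)=(2\pi)^{m-3}\,N(v)\prod_{i=1}^{m-1}\delta(x_i-x_m),
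\]
where $N(v)>0$ is the number of rational plane tropical curves whose ends have directions $v_i$ and lie on prescribed general lines, counted with Mikhalkin's multiplicities.
If $v$ is integral, then $N(v)=\deg(\ev)$ is the number of sheets of the gravituhedron $\cG_v$.
\end{theorem}

The lines are subject to one linear relation, and \eqref{eq:N} below is an explicit formula for $N(v)$ with nonnegative terms.
For primitive $v_i$, the number $N(v)$ counts the rational curves on the toric surface with rays $v_i$ that meet each boundary divisor once, at a prescribed point.
This is a genus zero logarithmic Gromov--Witten invariant, of the kind that governs the tropical vertex \cite{GPS10,MR20}.

\medskip

Finally, the real points of $\cM_v$ account for gauge theory.
Let $\cM_v^+$ be the cell of real curves with $x_1<\dots<x_m$ and $\tau\in\R^2_{>0}$.
Let $\cA_v^{\mathrm{YM}}$ be the color-ordered single-minus gluon amplitude \cite{GLSSW26a}.

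\begin{proposition}\label{prop:gluon}
For every generic real $v$, the map $\Lambda=-\log|\ev|:\cM_v^+\to\R^{m-1}$ is proper.
With the orientations of Section \ref{sec:gluons},
\[
\cA^{\mathrm{YM}}_v(x)=(2\pi)^{m-3}\,\deg(\Lambda)\prod_{i=1}^{m-1}\delta(x_i-x_m).
\]
\end{proposition}

\begin{remark}\label{rem:earlier}
Several ingredients are known separately.
The Laplacian form of the Hodges matrix underlies the tree formula \cite{NSVW10,FH12}.
The formula of Mason and Skinner \cite{MS10} writes the amplitude as a combination of Parke--Taylor factors on $n-1$ points, so the logarithmic nature of $\Omega_v$ is implicit there.
Cachazo \cite{Cac13} expressed Hodges' determinant as a resultant, which is the algebraic counterpart of Theorem \ref{thm:main}(iv).
On the geometric side, Kenyon and Okounkov \cite[Theorem 4]{KO06} used the Jacobian matrix of the boundary values to parametrize rational Harnack curves in $\PP^2$; see \cite{Ola17} for other toric surfaces.
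The relation $b_1\cdots b_m=1$ is Mikhalkin's Menelaus condition \cite{Mik17}.
The equality of $\deg(\ev)$ with a tropical count is a case of the correspondence theorem \cite{Mik05,GPS10}, which we reprove in the form we need.
The new results are the geometry $\cG_v$ and the identification of the three amplitudes with the Jacobian, the degree and the real degree of one map.
\end{remark}

\noindent\textbf{Structure of the paper.}
Section \ref{sec:prelim} collects what we need on Hodges' formula, canonical forms and tropical curves.
In Section \ref{sec:gravituhedron} we study the map $\ev$ and prove Theorem \ref{thm:main}.
In Section \ref{sec:single} we compute its degree and compare it with Feynman diagrams, which gives Theorem \ref{thm:single} and Proposition \ref{prop:gluon}.

\medskip

\noindent\textbf{AI Disclosure.}
This article was written by an AI model. No proof relies on a computer calculation.

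\section{Preliminaries}\label{sec:prelim}

This section fixes notation and records one lemma on trees.

\subsection*{Hodges' Formula}

For spinors $\lambda_i,\wt\lambda_i\in\C^2$ with $\sum_{i=1}^n\lambda_i\wt\lambda_i^T=0$, put $\langle ij\rangle=\det(\lambda_i,\lambda_j)$ and $[ij]=\det(\wt\lambda_i,\wt\lambda_j)$.
The \emph{Hodges matrix} has the entries
\[
\Phi_{ij}=\frac{[ij]}{\langle ij\rangle}\quad(i\neq j),\qquad
\Phi_{ii}=-\sum_{j\neq i}\frac{[ij]}{\langle ij\rangle}\,
\frac{\langle j\xi\rangle\langle j\xi'\rangle}{\langle i\xi\rangle\langle i\xi'\rangle}.
\]
The entry $\Phi_{ii}$ is the same for all reference spinors with $\langle i\xi\rangle\langle i\xi'\rangle\neq0$.
To obtain $\wt M_n$, delete three rows and the same three columns $i,j,k$, take the determinant, and divide by $(\langle ij\rangle\langle ik\rangle\langle jk\rangle)^2$.
The result does not depend on $i,j,k$; see \cite{Hod12} and \cite[Section 3]{KVY26}.

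In the chart \eqref{eq:chart} we use $\xi=\xi'=\lambda_n$ in the first $m$ rows, and we delete $1,2,n$. This gives
\begin{equation}\label{eq:hodges}
\Phi_{ij}=\frac{q_{ij}}{p_{ij}},\qquad
\Phi_{ii}=-\sum_{j\in[m]\setminus i}\frac{q_{ij}}{p_{ij}},\qquad
\wt M_n=\frac{\det(\Phi_{ij})_{3\leq i,j\leq m}}{p_{12}^2}.
\end{equation}
From now on $\Phi$ denotes this symmetric $m\times m$ block.

\subsection*{Canonical Forms}

Let $U\subset\C^d$ be the complement of a hyperplane arrangement.
A $d$-form on $U$ is \emph{logarithmic} if it has at most simple poles along the boundary of a normal crossing compactification.
For example, a wedge product of $\dlog$'s of units is logarithmic.
Every class in $H^d(U,\C)$ is represented by exactly one logarithmic form.

The \emph{canonical form} of a Borel--Moore cycle $\sigma\in H_d^{\mathrm{BM}}(U)$ is the logarithmic form which represents $(2\pi\ii)^d$ times the Poincar\'e dual of $\sigma$.
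This is the construction of \cite{BD25} in the case of arrangements, and we follow the sign conventions there.
Canonical forms are additive under triangulation, and taking residues corresponds to taking boundaries.
The suitably oriented orthant $\R^d_{>0}\subset(\C^\times)^d$ has the canonical form $\dlog z_1\wedge\dots\wedge\dlog z_d$.

\subsection*{Trees and Tropical Curves}

Let $\Gamma$ be a trivalent tree with leaves $[m]$, rooted at the leaf $m$.
We identify each trivalent vertex with the set $I\subset[m-1]$ of leaves below it.
The top vertex is $[m-1]$.
The other $m-3$ trivalent vertices form a set $E(\Gamma)$, which also labels the internal edges.
We write $I^+$ for the parent of $I\in E(\Gamma)$.
Each trivalent vertex is the disjoint union of its two children $A$ and $B$, and we put
\[
\mu_\Gamma\coloneqq\prod_{\text{vertices }A\sqcup B}[v_A,v_B].
\]
The sign of $\mu_\Gamma$ depends on an ordering of the children.
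If $\Gamma$ is planar for the order $1,\dots,m$, we take $A$ to the left of $B$.
For generic $v$ we have $\mu_\Gamma\neq0$.

Let $\Theta=\{\theta\in\R^m\mid\sum\theta_i=0\}$, with the measure $d\theta_1\cdots d\theta_{m-1}$, and write $\theta_I=\sum_{i\in I}\theta_i$.
Define a linear map
\begin{equation}\label{eq:trop}
\theta^\Gamma:\R^2\times\R^{E(\Gamma)}\longrightarrow\Theta,\qquad
\theta^\Gamma_i(y,\ell)=\Big[v_i,\;y+\sum_{i\in I\in E(\Gamma)}\ell_Iv_I\Big].
\end{equation}
Let $C_\Gamma\subset\Theta$ be the image of $\R^2\times\R_{\geq0}^{E(\Gamma)}$.

A point $(y,\ell)$ with $\ell\geq0$ is a plane tropical curve.
Its top vertex is at $y$, its edge $I$ is the vector $\ell_Iv_I$, and its $i$-th end has direction $v_i$.
This end lies on the line $\{Y\mid[v_i,Y]=\theta_i^\Gamma\}$.
The Mikhalkin multiplicity of the curve is $|\mu_\Gamma|$.

\begin{lemma}\label{lem:tree}
We have $|\det\theta^\Gamma|=|\mu_\Gamma|$.
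Suppose that $v$ is generic and $\theta=\theta^\Gamma(y,\ell)$.
If $I\in E(\Gamma)$ has children $A,B$ and sibling $C$, then
\begin{equation}\label{eq:length}
\ell_I=\ell_I(\theta)\coloneqq
\frac{\theta_A[v_B,v_C]+\theta_B[v_C,v_A]+\theta_C[v_A,v_B]}{[v_A,v_B]\,[v_I,v_C]}.
\end{equation}
\end{lemma}

\begin{proof}
For $m=3$ the determinant is $[v_1,v_2]$.
For $m\geq4$, choose $I=\{i,j\}\in E(\Gamma)$.
The variable $\ell_I$ occurs only in $\theta_i$ and $\theta_j$, with coefficients $q_{ij}$ and $-q_{ij}$.
The sum $\theta_i+\theta_j$ and the other $\theta_k$ form the map \eqref{eq:trop} of the tree in which $I$ is a leaf with vector $v_I$.
The first claim follows by induction.

For the second claim, let $Y=y+\sum_{J\supseteq I}\ell_Jv_J$ be the position of the vertex $I$.
Summing \eqref{eq:trop} over $A$, over $B$ and over $C$ gives
\[
\theta_A=[v_A,Y],\qquad\theta_B=[v_B,Y],\qquad\theta_C=[v_C,Y-\ell_Iv_I].
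\]
The first two equations yield $Y=(\theta_Av_B-\theta_Bv_A)/[v_A,v_B]$, and then the third yields \eqref{eq:length}.
\end{proof}

\section{The Evaluation Map and the Gravituhedron}\label{sec:gravituhedron}

Here we prove Theorem \ref{thm:main}.
Throughout the section, $v$ is generic and integral.

\subsection{Rational Curves and Their Boundary Values}

For $u=(u',u'')\in\Z^2$ and $z\in\C^\times$, write $z^u=(z^{u'},z^{u''})\in T$.
Let $\chi_u(\tau)=\tau_1^{-u''}\tau_2^{u'}$, so that $\chi_u(z^w)=z^{[u,w]}$.

\begin{definition}
A \emph{curve of degree $v$} consists of distinct points $x_1,\dots,x_m\in\PP^1$ and a morphism $f:\PP^1\setminus\{x_1,\dots,x_m\}\to T$ whose order at $x_i$ is $v_i$.
We denote by $\cM_v$ the space of such curves modulo automorphisms of $\PP^1$.
\end{definition}

Every such curve has the form $f(t)=\tau\prod_{x_j\neq\infty}(x_j-t)^{v_j}$ with $\tau\in T$.
Thus $\cM_v$ is a $T$-torsor over $M_{0,m}$.
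Setting $(x_1,x_2,x_m)=(0,1,\infty)$ trivializes it, and exhibits $\cM_v$ as the complement of a hyperplane arrangement in $\C^{m-1}$.
Two local trivializations differ by a function on $M_{0,m}$.
Therefore $\omega_T\wedge\Omega$ is well defined for every form $\Omega$ of top degree on $M_{0,m}$.

Since $[v_i,v_i]=0$, the function $\chi_{v_i}\circ f$ is regular and nonzero at $x_i$.
Put $\kappa(u)=1$ if $u\in2\Z^2$, and $\kappa(u)=-1$ otherwise.

\begin{definition}\label{def:boundary}
The $i$-th \emph{boundary value} of $f$ is $b_i\coloneqq\kappa(v_i)\,(\chi_{v_i}\circ f)(x_i)$.
If all the $x_j$ are finite, then
\begin{equation}\label{eq:b}
b_i=\kappa(v_i)\,\chi_{v_i}(\tau)\prod_{j\neq i}(x_j-x_i)^{q_{ij}}.
\end{equation}
\end{definition}

\begin{lemma}
We have $b_1\cdots b_m=1$.
\end{lemma}

\begin{proof}
By \eqref{eq:b} and $\sum v_i=0$, the product equals $(-1)^{\sum_{i<j}q_{ij}}\prod_i\kappa(v_i)$.
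A check modulo $2$ shows that $\kappa(u+w)=(-1)^{[u,w]}\kappa(u)\kappa(w)$.
Hence the product equals $\kappa(\sum v_i)=1$.
\end{proof}

So $\ev$ maps to $\TT$.
On $\TT$ we fix the invariant form
\[
\omega\coloneqq\dlog b_1\wedge\dlog b_3\wedge\dots\wedge\dlog b_m=-\,\dlog b_2\wedge\dots\wedge\dlog b_m .
\]
Omitting a different $b_i$ changes it at most by a sign.

\begin{remark}
By \eqref{eq:b}, membership in $\cG_v$ depends only on the phases of $\tau$ and of the $p_{ij}$.
The phases of the $p_{ij}$ form the phirotope of $\lambda$, which appears in \cite[Section 4.3]{KVY26}.
It plays the role here that the chirotope plays for the positive Grassmannian.
\end{remark}

\subsection{The Hodges Matrix as a Jacobian}

Comparing \eqref{eq:b} with \eqref{eq:hodges}, we find
\begin{equation}\label{eq:jac}
\frac{\partial\log b_i}{\partial x_j}=\Phi_{ij}\qquad\text{for all }i,j\in[m].
\end{equation}
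This includes the diagonal entries. We now compute the Jacobian determinant on $\cM_v$.

\begin{proposition}\label{prop:jacobian}
Fix distinct values $x_1,x_2,x_3\in\C$, and use $\tau,x_4,\dots,x_m$ as coordinates on an open subset of $\cM_v$.
Then $\ev^*\omega=\omega_T\wedge\Omega_v$, where
\[
\Omega_v=p_{12}\,p_{13}\,p_{23}\,\wt M_n\;dx_4\wedge\dots\wedge dx_m .
\]
In particular, these expressions glue to a regular form $\Omega_v$ on $M_{0,m}$.
\end{proposition}

\begin{proof}
For $w\in\C^2$, let $c(w)$ be the column vector with entries $[v_i,w]$.
Let $\Phi_j$ be the $j$-th column of $\Phi$.
By \eqref{eq:b} and \eqref{eq:jac}, the coefficient of $\omega_T\wedge dx_4\wedge\dots\wedge dx_m$ in $\dlog b_2\wedge\dots\wedge\dlog b_m$ is
\[
D=\det\big(c(w),\,c(W),\,\Phi_4,\dots,\Phi_m\big).
\]
Here $w,W$ is any basis of $\C^2$ with $[w,W]=1$, and the first row is omitted.
By continuity we may assume that $\sum x_jv_j\neq0$, and we take $W=\sum x_jv_j$.

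For every vector $g$ we have $(\Phi g)_i=\sum_{j\neq i}q_{ij}(g_j-g_i)/(x_j-x_i)$.
Since $\sum_jq_{ij}=0$, this gives
\begin{equation}\label{eq:kernel}
\Phi\,(1)_j=0,\qquad\Phi\,(x_j)_j=0,\qquad\Phi\,(x_j^2)_j=c(W).
\end{equation}
Hence $c(W)=\Phi g$ for $g_j=(x_j-x_1)(x_j-x_2)$.
Modulo the columns $\Phi_4,\dots,\Phi_m$, this vector is $p_{13}p_{23}\Phi_3$. Therefore
\[
D=p_{13}\,p_{23}\det\big(c(w),\Phi_3,\dots,\Phi_m\big).
\]
Now replace the row with label $2$ by $\sum_{i\geq2}(x_i-x_1)\cdot(\text{row }i)$.
This multiplies the determinant by $p_{12}$.
By \eqref{eq:kernel} and the symmetry of $\Phi$, the new row is $([W,w],0,\dots,0)=(-1,0,\dots,0)$.
We conclude that
\[
D=-\frac{p_{13}\,p_{23}}{p_{12}}\det(\Phi_{ij})_{3\leq i,j\leq m}=-p_{12}\,p_{13}\,p_{23}\,\wt M_n .
\]
This proves the formula.
The charts cover $\cM_v$ and the form $\ev^*\omega$ is globally defined, so the local expressions glue.
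\end{proof}

\begin{remark}
The proposition shows that $\wt M_n\,dx_1\cdots dx_m$ is invariant under M\"obius transformations of the $x_i$ \emph{at fixed} $v$.
This symmetry differs from the Lorentz group, which rescales the $v_i$.
The Haar form $dx_1\,dx_2\,dx_3/(p_{12}p_{13}p_{23})$ that we divide out has a double pole on the blowup of $x_1=x_2=x_3$.
So there is no conflict with the known non-logarithmic behavior of gravity amplitudes.
\end{remark}

Next we describe the kernel of $d\ev$.
Consider the $\C^2$-valued one-form
\[
\alpha\coloneqq\dlog f=\sum_j\frac{v_j\,dt}{t-x_j}.
\]
Let $Z$ be the divisor of common zeros of its two components on $\PP^1$.
It is supported on the points where $f$ is not an immersion.

\begin{proposition}\label{prop:cusp}
The kernel of $d\ev$ at $f$ has dimension $\deg Z$.
Hence $\wt M_n$ vanishes if and only if $f$ has a cusp.
\end{proposition}

\begin{proof}
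Take all the $x_j$ finite.
A first-order variation of $(\tau,x)$ changes $\log f$ by
\[
\zeta(t)=\dot\tau+\sum_j\frac{\dot x_j\,v_j}{x_j-t},\qquad\dot\tau\in\C^2 .
\]
These $\zeta$ are exactly the $\C^2$-valued rational functions with at most simple poles at the $x_j$, polar parts along the $v_j$, and no other poles.
The trivial variations are the contractions $\iota_X\alpha$ with $X\in H^0(T_{\PP^1})$.

The one-form $[\alpha,\zeta]$ is regular away from the $x_i$.
Its pole at $x_i$ is at most simple, because $[v_i,v_i]=0$, and the residue there is
\[
[v_i,\dot\tau]+\sum_{j\neq i}q_{ij}\,\frac{\dot x_j-\dot x_i}{x_j-x_i}.
\]
This is the variation of $\log b_i$.
So $\zeta$ lies in the kernel of $d\ev$ if and only if $[\alpha,\zeta]=0$.
That means $\zeta=\iota_X\alpha$ for a rational vector field $X$.
Such a contraction has the allowed poles exactly when the poles of $X$ are bounded by $Z$.
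The kernel is therefore $H^0(T_{\PP^1}(Z))/H^0(T_{\PP^1})$, of dimension $\deg Z$.
The last claim follows from Proposition \ref{prop:jacobian}.
\end{proof}

\subsection{Corners and Finiteness}

The points of $\overline M_{0,m}$ where $m-3$ boundary divisors meet are called \emph{corners}.
They are indexed by the trivalent trees $\Gamma$.
We introduce coordinates adapted to a corner.

Put $x_m=\infty$.
For each trivalent vertex $I=A\sqcup B$ of $\Gamma$, choose $i\in A$ and $j\in B$, and set $\delta_I=x_j-x_i$.
The chosen pairs inside any vertex $J$ form a spanning tree on the set $J$.
So if $J$ is the smallest vertex containing two leaves $i$ and $j$, then
\begin{equation}\label{eq:diff}
x_j-x_i=\pm\,\delta_J+\big(\text{an integer combination of the }\delta_I\text{ with }I\subsetneq J\big).
\end{equation}
Define
\[
\epsilon_I=\delta_I/\delta_{I^+}\quad(I\in E(\Gamma)),\qquad
\hat\tau=\tau\,\delta_{[m-1]}^{-v_m}.
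\]
These $m-1$ functions are invariant under affine changes of $t$, and they freely generate the function field of $\cM_v$.
The $\epsilon_I$ are local coordinates on $\overline M_{0,m}$ at the corner $\Gamma$.
Substituting \eqref{eq:diff} in the definition of $b_i$, we obtain
\begin{equation}\label{eq:corner}
b_i=\pm\,\chi_{v_i}(\hat\tau)\prod_{i\in I\in E(\Gamma)}\epsilon_I^{[v_i,v_I]}\cdot u_i(\epsilon).
\end{equation}
Here $u_i$ is a product of integer powers of the ratios $\pm(x_j-x_i)/\delta_J$, which are polynomials in $\epsilon$ with constant term $1$.
The exponents of the monomial in \eqref{eq:corner} form the matrix of $\theta^\Gamma$.

\begin{corollary}
The iterated residue of $\Omega_v$ at the corner $\Gamma$ is $\pm\mu_\Gamma$.
\end{corollary}

\begin{proof}
Combine \eqref{eq:corner} with Proposition \ref{prop:jacobian} and Lemma \ref{lem:tree}.
\end{proof}

\begin{lemma}\label{lem:valuation}
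Let $K\supset\C$ be a field with a real valuation $\nu$ that is trivial on $\C$.
For every $K$-point of $\cM_v$ there is a tree $\Gamma$ with the following properties:
\begin{enumerate}[label=(\alph*)]
\item $\nu(x_j-x_i)=\nu(\delta_J)$ for all $i<j<m$, where $J$ is as in \eqref{eq:diff};
\item $\nu(\epsilon_I)\geq0$ for all $I\in E(\Gamma)$;
\item $\nu(b_i)=\theta_i^\Gamma\big(\nu(\hat\tau),\nu(\epsilon)\big)$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Intersect the balls of the valued field $K$ with $\{x_1,\dots,x_{m-1}\}$.
This gives a nested family of subsets of $[m-1]$, which we refine to a trivalent tree $\Gamma$.
The ultrametric inequality gives (a) and (b).
By (a) we have $\nu(u_i)=0$, so (c) follows from \eqref{eq:corner}.
\end{proof}

\begin{proposition}\label{prop:finite}
The morphism $\ev:\cM_v\to\TT$ is finite and surjective.
\end{proposition}

\begin{proof}
We check the valuative criterion of properness.
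Let $R\supset\C$ be a discrete valuation ring with fraction field $K$.
Take a $K$-point of $\cM_v$ for which all the $b_i$ are units of $R$, and let $\Gamma$ be as in Lemma \ref{lem:valuation}.
Since $v$ is generic, $\theta^\Gamma$ is invertible by Lemma \ref{lem:tree}.
Hence $\nu(\hat\tau)=0$ and $\nu(\epsilon)=0$, and so all the differences $x_j-x_i$ have the same valuation.

Normalize $x_1=0$ and $x_2=1$.
Then these differences and the coordinates of $\tau$ are units, so the point extends to an $R$-point of $\cM_v$.
Thus $\ev$ is proper.
A proper morphism of affine varieties is finite.
It is surjective because $\TT$ is irreducible and has the same dimension as $\cM_v$.
\end{proof}

\subsection{The Canonical Form and Its Residues}

We orient $\TT_{>0}=\TT\cap\R^m_{>0}$ so that its canonical form is $\omega$.
By definition, $\cG_v=\ev^{-1}(\TT_{>0})$.

\begin{proposition}\label{prop:canonical}
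The set $\cG_v$ is semialgebraic of pure dimension $d=m-1$.
With the orientation pulled back from $\TT_{>0}$, it is a Borel--Moore cycle with multiplicity one.
Its canonical form is $\omega_T\wedge\Omega_v$.
\end{proposition}

\begin{proof}
Let $B\subsetneq\TT$ be the branch locus of $\ev$.
Every nonempty open subset of $\TT_{>0}$ is Zariski dense in $\TT$, so $B\cap\TT_{>0}$ has real dimension less than $d$.
The set $\cG^\circ=\ev^{-1}(\TT_{>0}\setminus B)$ is a covering space of $\TT_{>0}\setminus B$, hence an oriented $d$-manifold.
As $\ev$ is finite, $\cG_v\setminus\cG^\circ$ has dimension less than $d$.
A finite surjective morphism of smooth varieties is open, so $\cG^\circ$ is dense in $\cG_v$.

Now pull back the Thom class of $\TT_{>0}$, which lies in $H^d(\TT,\TT\setminus\TT_{>0})$.
This gives a class
\[
\sigma\in H^d(\cM_v,\cM_v\setminus\cG_v)\cong H_d^{\mathrm{BM}}(\cG_v).
\]
The map $\ev$ is a local biholomorphism along $\cG^\circ$, so $\sigma$ restricts to the fundamental class of $\cG^\circ$.
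The restriction $H_d^{\mathrm{BM}}(\cG_v)\to H_d^{\mathrm{BM}}(\cG^\circ)$ is injective, because the complement has smaller dimension.
Hence $\sigma$ is the fundamental cycle of $\cG_v$, with multiplicity one.

By construction, the Poincar\'e dual of $\sigma$ in $\cM_v$ is the pullback of the Poincar\'e dual of $\TT_{>0}$.
After multiplication by $(2\pi\ii)^d$, it is represented by $\ev^*\omega$.
This form is a wedge product of $\dlog$'s of units, hence logarithmic.
So it is the canonical form, and Proposition \ref{prop:jacobian} identifies it with $\omega_T\wedge\Omega_v$.
\end{proof}

Every boundary divisor of $\overline M_{0,m}$ is of the form $D_I$ with $I\subset[m-1]$ and $2\leq|I|\leq m-2$.
The degrees $v'$ and $v''$ in Theorem \ref{thm:main}(iii) are again generic.

\begin{proposition}\label{prop:residue}
We have $\Res_{D_I}\Omega_v=\pm\,\Omega_{v'}\wedge\Omega_{v''}$.
\end{proposition}

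\begin{proof}
Put $x_m=\infty$ and $J=[m-1]\setminus I$.
Write $x_i=s+\epsilon x_i'$ for $i\in I$.
Fix two of the $x_i'$, and two of the points $s,(x_j)_{j\in J}$.
Then $\epsilon$ is a local equation of $D_I$.
Consider the following curves of degrees $v'$ and $v''$:
\[
f'(t)=\tau'\prod_{i\in I}(x_i'-t)^{v_i},\qquad
f''(t)=\tau\,(s-t)^{v_I}\prod_{j\in J}(x_j-t)^{v_j},
\]
where $\tau'=\epsilon^{v_I}\tau^\circ$ and $\tau^\circ=\tau\prod_{j\in J}(x_j-s)^{v_j}$.
Denote their boundary values by $b'$ and $b''$.

For $i\in I$ and $j\in J$, the ratios $b_i/b_i'$ and $b_j/b_j''$ are regular along $\epsilon=0$ and equal to $1$ there.
Such factors do not affect the residue of a wedge product of $\dlog$'s.
So $\ev^*\omega$ has the same residue, up to sign, as
\[
\bigwedge_{i\in I}\dlog b_i'\wedge\bigwedge_{j\in J}\dlog b_j''
=\pm\,\dlog\tau_1'\wedge\dlog\tau_2'\wedge\Omega_{v'}\wedge\bigwedge_{j\in J}\dlog b_j''.
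\]
In this equality we applied Proposition \ref{prop:jacobian} to $v'$. Next,
\[
\dlog\tau_1'\wedge\dlog\tau_2'=\dlog\epsilon\wedge\dlog\chi_{v_I}(\tau^\circ)+\dlog\tau_1^\circ\wedge\dlog\tau_2^\circ ,
\]
and $\chi_{v_I}(\tau^\circ)$ is, up to sign, the boundary value $b_s''$ of $f''$ at $s$.
The residue is therefore $\pm\,\Omega_{v'}\wedge\dlog b_s''\wedge\bigwedge_{j\in J}\dlog b_j''$.
By Proposition \ref{prop:jacobian} for $v''$, this equals $\pm\,\omega_T\wedge\Omega_{v'}\wedge\Omega_{v''}$.
\end{proof}

For $I=\{i,j\}$ we have $\Omega_{v'}=\pm q_{ij}$, and we recover the holomorphic collinear limit of gravity amplitudes.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) is Proposition \ref{prop:jacobian}.
Part (ii) consists of Propositions \ref{prop:finite} and \ref{prop:canonical}.
Part (iii) is Proposition \ref{prop:residue}, and part (iv) follows from Propositions \ref{prop:jacobian} and \ref{prop:cusp}.
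\end{proof}

\begin{example}\label{ex:five}
Let $n=5$ and $v=\big((1,0),(0,1),(1,2),(-2,-3)\big)$. Then
\[
(q_{12},q_{13},q_{14},q_{23},q_{24},q_{34})=(1,2,-3,-1,2,1).
\]
Put $(x_1,x_2,x_3,x_4)=(0,1,z,\infty)$.
The values $b_1$ and $b_2$ determine $\tau$ once $z$ is given, and
\[
\frac{b_3}{b_1b_2^2}=\frac{(1-z)^3}{z^4}.
\]
So $\cG_v$ is the product of $\R_{>0}^2$ with the set $\{z\in\C\mid(1-z)^3/z^4\in\R_{>0}\}$.
This set consists of four arcs starting at $0$.
One is the negative real axis.
The other three end at $1$: they are the interval $(0,1)$ and a pair of complex conjugate arcs.
Its canonical form is, up to sign,
\[
3\,\dlog(z-1)-4\,\dlog z=\frac{(4-z)\,dz}{z(z-1)}.
\]
On the other hand, \eqref{eq:hodges} gives
\[
\lim_{x_4\to\infty}x_4^2\,\wt M_5=\frac{(2-z)(2+z)}{z(1-z)}-1=\frac{4-z}{z(1-z)},
\]
as predicted.
The zero $z=4$ is the gravity divisor.
The corresponding curve has a cusp at $t=-2$.
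\end{example}

\begin{remark}
The other helicity sectors are visible in the same picture.
Put the $n$-th puncture at infinity.
The scattering equations for $\sigma_1,\dots,\sigma_m$ then read $\sum_{j\neq i}q_{ij}(x_j-x_i)/(\sigma_j-\sigma_i)=0$.
They say that $x$ lies in the kernel of $\Phi(\sigma)$.
If $x$ is not an affine function of $\sigma$, then this kernel has dimension at least three by \eqref{eq:kernel}.
Hence every solution other than the MHV solution defines a cuspidal curve.
\end{remark}

\section{Single-Minus Amplitudes and Curve Counts}\label{sec:single}

We now turn from the Jacobian of $\ev$ to its degree.
The link to physics is that the Schwinger parameters of a Feynman diagram are the edge lengths of a tropical curve.

\subsection{The Number of Sheets}

Let $v$ be generic and real.
We call $\theta\in\Theta$ \emph{general} if none of the linear forms \eqref{eq:length}, for any tree, vanishes at $\theta$.
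For such $\theta$ we put
\begin{equation}\label{eq:N}
N(v)\coloneqq\sum_{\Gamma:\ \theta\in C_\Gamma}|\mu_\Gamma|
=\sum_\Gamma|\mu_\Gamma|\prod_{I\in E(\Gamma)}\mathbf 1_{\ell_I(\theta)>0}.
\end{equation}
This is the weighted number of tropical curves whose $i$-th end lies on the line $[v_i,Y]=\theta_i$.

\begin{proposition}\label{prop:degree}
The number $N(v)$ does not depend on the general point $\theta$.
If $v$ is integral, then $N(v)=\deg(\ev)$.
\end{proposition}

\begin{proof}
First let $v$ be integral.
The sum \eqref{eq:N} is locally constant in $\theta$, so we may assume that $\theta_1,\dots,\theta_{m-1}$ are linearly independent over $\Q$.
We will use the following fact.
If free generators of a field over $\C$ are assigned $\Q$-independent real values, then exactly one valuation trivial on $\C$ takes these values.
It is the monomial valuation. Its residue field is $\C$, and its value group is generated by the given values.

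Let $\nu$ be the valuation of $K=\C(\TT)$ with $\nu(b_i)=\theta_i$, and let $L=\C(\cM_v)$.
The residue field is algebraically closed of characteristic zero.
So the fundamental equality of valuation theory \cite[Chapter 3]{EP05} reads
\[
\deg(\ev)=[L:K]=\sum_{\nu'}\big[\nu'(L^\times):\nu(K^\times)\big],
\]
where $\nu'$ runs over the extensions of $\nu$ to $L$.

Given $\nu'$, Lemma \ref{lem:valuation} provides a tree $\Gamma$ with $\theta=\theta^\Gamma(y,\ell)$, where $y=\nu'(\hat\tau)$ and $\ell=\nu'(\epsilon)\geq0$.
The $m-1$ coordinates of $(y,\ell)$ are $\Q$-independent, since their span contains the $\theta_i$.
In particular all $\ell_I$ are positive, so $\Gamma$ is determined by the values $\nu'(x_j-x_i)$.
Moreover, $\nu'$ is the monomial valuation in $\hat\tau,\epsilon$ with weights $(\theta^\Gamma)^{-1}(\theta)$.
Thus $\nu'$ is determined by $\Gamma$, and its index is $|\det\theta^\Gamma|=|\mu_\Gamma|$.

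Conversely, let $\theta\in C_\Gamma$.
The monomial valuation with weights $(\theta^\Gamma)^{-1}(\theta)$ is positive on the $\epsilon_I$, so it vanishes on the $u_i$ in \eqref{eq:corner}.
It therefore takes the value $\theta_i$ on $b_i$, and it extends $\nu$.
This proves that $\deg(\ev)=N(v)$.

Replacing $v$ by $cv$ with $c>0$ preserves the cones $C_\Gamma$ and multiplies every $\mu_\Gamma$ by $c^{2(m-2)}$.
So \eqref{eq:N} is independent of $\theta$ for rational $v$.
For real $v$ and two general points $\theta$ and $\theta'$, both sums are continuous near $v$.
They agree at the nearby rational points, hence also at $v$.
\end{proof}

\subsection{Single-Minus Gravitons}

In light-cone gauge, a tree diagram with a single negative helicity uses only the cubic vertex of self-dual gravity.
For two momenta whose first rows are $v_A$ and $v_B$, this vertex is $[v_A,v_B]^2$.
The color-ordered vertex of self-dual Yang--Mills theory is $[v_A,v_B]$; see \cite{MO11,GLSSW26a,GLSSW26b}.
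The square of the momentum through the edge $I$ is
\[
P_I^2=\det\Big(\sum_{i\in I}\lambda_i\wt\lambda_i^T\Big)=\Big[v_I,\sum_{i\in I}x_iv_i\Big].
\]
We strip off the couplings, constant phases, the helicity factor and $\delta^2(\sum v_i)$.
The amplitudes are then the following distributions in $x\in\R^m$:
\begin{equation}\label{eq:feynman}
\cA_v^{\mathrm{GR}}=\sum_\Gamma\mu_\Gamma^2\,F_\Gamma,\qquad
\cA_v^{\mathrm{YM}}=\sum_{\Gamma\text{ planar}}\mu_\Gamma\,F_\Gamma,
\end{equation}
where
\[
F_\Gamma=\delta^2\Big(\sum_{i=1}^m x_iv_i\Big)\prod_{I\in E(\Gamma)}\frac{\ii}{P_I^2+\ii0}.
\]

\begin{lemma}\label{lem:schwinger}
For generic real $v$, the distribution $F_\Gamma$ is well defined, and
\[
F_\Gamma(x)=\frac1{(2\pi)^2\,|\mu_\Gamma|}\int_{C_\Gamma}e^{-\ii\sum_i x_i\theta_i}\,d\theta .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:trop} we have
\[
\sum_ix_i\,\theta_i^\Gamma(y,\ell)=\Big[\sum_ix_iv_i,\;y\Big]-\sum_{I\in E(\Gamma)}\ell_IP_I^2 .
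\]
As $\theta^\Gamma$ is invertible, the two components of $\sum x_iv_i$ and the $P_I^2$ are independent linear forms in $x$.
So the product defining $F_\Gamma$ makes sense.
Now insert
\[
\delta^2(W)=\frac1{(2\pi)^2}\int_{\R^2}e^{-\ii[W,y]}\,dy,\qquad
\frac{\ii}{P_I^2+\ii0}=\int_0^\infty e^{\ii\ell_IP_I^2}\,d\ell_I ,
\]
and change variables from $(y,\ell)$ to $\theta$.
The Jacobian is $|\mu_\Gamma|$ by Lemma \ref{lem:tree}.
\end{proof}

Thus one factor of the numerator $\mu_\Gamma^2$ cancels a Jacobian, and the other is the multiplicity of a tropical curve.

\begin{proof}[Proof of Theorem \ref{thm:single}]
By Lemma \ref{lem:schwinger},
\[
\cA_v^{\mathrm{GR}}(x)=\frac1{(2\pi)^2}\int_\Theta\Big(\sum_{\Gamma:\ \theta\in C_\Gamma}|\mu_\Gamma|\Big)\,e^{-\ii\sum_{i<m}(x_i-x_m)\theta_i}\,d\theta_1\cdots d\theta_{m-1}.
\]
By Proposition \ref{prop:degree}, the inner sum equals the constant $N(v)$ almost everywhere.
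The remaining integral is $(2\pi)^{m-1}\prod_{i<m}\delta(x_i-x_m)$.

Choosing $\theta$ inside a given cone shows that $N(v)\geq|\mu_\Gamma|>0$ for every $\Gamma$.
For integral $v$ we have $N(v)=\deg(\ev)$.
This is the number of sheets of $\cG_v\to\TT_{>0}$, because the branch locus meets $\TT_{>0}$ in a set of smaller dimension.
\end{proof}

\begin{example}
For $m=3$ we get $N(v)=|q_{12}|$.
For $m=4$ the three trees have $|\mu_\Gamma|=|q_{12}q_{34}|$, $|q_{13}q_{24}|$ and $|q_{14}q_{23}|$.
The three cones are half-spaces with a common boundary. Averaging \eqref{eq:N} over $\pm\theta$ gives
\[
N(v)=\tfrac12\big(|q_{12}q_{34}|+|q_{13}q_{24}|+|q_{14}q_{23}|\big).
\]
In Example \ref{ex:five} this is $\frac12(1+4+3)=4$, the number of arcs.
\end{example}

\begin{example}
Let $v$ be generic and integral, with $v_m$ primitive.
Suppose that $q_{ij}>0$ for $i<j<m$, and that $q_{im}<0$ for $i\leq m-2$.
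Put $x_m=\infty$ and $x_{m-1}=0$.
Prescribing $b_m$ and rescaling $t$ fixes $\tau$.
A fiber of $\ev$ is then given by the equations
\[
\prod_{i<j<m}(x_j-x_i)^{q_{ij}}=c_i\prod_{j<i}(x_j-x_i)^{q_{ji}}\qquad(1\leq i\leq m-2),
\]
with constants $c_i\neq0$.
In each equation the degree on the left exceeds the degree on the right by $-q_{im}$.
The left sides vanish simultaneously only at $x=0$, so there are no solutions at infinity.
No solution has two equal points: the equation for the smallest index involved would have only its left side zero.
B\'ezout's theorem gives
\[
N(v)=\prod_{i=1}^{m-2}\ \sum_{i<j<m}q_{ij}=\prod_{i=1}^{m-2}\ \frac12\sum_{j=1}^m|q_{ij}| .
\]
This is a product of $m-2$ soft factors, as found in \cite{GLSSW26b} for the restricted decay region.
\end{example}

\subsection{Single-Minus Gluons and Real Curves}\label{sec:gluons}

We finish with the real analogue.
Put $x_m=\infty$, and choose $w\in\R^2$ with $[v_m,w]=1$.
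After rescaling $t$, a curve in $\cM_v^+$ has $-\log\tau=sw$ for a unique $s\in\R$.
Together with
\[
\gamma_k=-\log(x_{k+1}-x_k)\qquad(1\leq k\leq m-2),
\]
this gives coordinates $(s,\gamma)$ on $\cM_v^+\cong\R^{m-1}$.
The map $\Lambda=-\log|\ev|:\cM_v^+\to\Theta$ has the components
\[
\Lambda_m=s,\qquad
\Lambda_i=s\,[v_i,w]-\sum_{j\in[m-1]\setminus i}q_{ij}\log|x_j-x_i|\quad(i<m).
\]
These formulas make sense for all real $v$.
We orient the source by $(s,\gamma_1,\dots,\gamma_{m-2})$ and the target by $(\theta_m,\theta_{[1]},\dots,\theta_{[m-2]})$, where $\theta_{[k]}=\theta_1+\dots+\theta_k$.

\begin{proof}[Proof of Proposition \ref{prop:gluon}]
For $i<j<m$, the difference between $-\log(x_j-x_i)$ and $\min_{i\leq k<j}\gamma_k$ is bounded.
Replacing the first by the second in $\Lambda$ gives a continuous piecewise linear map $\Lambda^{\mathrm{trop}}$, at bounded distance from $\Lambda$.

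In a planar tree $\Gamma$, each trivalent vertex $A\sqcup B$ corresponds to the gap $k=\max A$ between its children.
Consider the cone on which the $\gamma_k$ weakly increase away from the root.
As $\Gamma$ varies, these cones tile $\cM_v^+$.
On the cone of $\Gamma$ we have $\Lambda^{\mathrm{trop}}=\theta^\Gamma(y,\ell)$, where
\[
y=sw-\gamma_{\mathrm{top}}\,v_m,\qquad\ell_I=\gamma_I-\gamma_{I^+},
\]
and $\gamma$ is now indexed by vertices.
So the cone is mapped linearly and bijectively onto $C_\Gamma$.
It follows that $\Lambda^{\mathrm{trop}}$ is proper.
Then $\Lambda$ is proper too, and the straight-line homotopy shows that both maps have the same degree.

It remains to find the orientation of each linear piece.
We have $\theta_m=s$ and
\[
\theta_{[k]}=s\,[v_{[k]},w]+\sum_{i\leq k<j<m}q_{ij}\min_{i\leq l<j}\gamma_l .
\]
Let $A\sqcup B$ be the vertex of the gap $k$.
The minimum equals $\gamma_k$ if $i\in A$ and $j\in B$.
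Otherwise it is attained at a proper ancestor of this vertex.
So the Jacobian matrix is triangular with respect to ancestry, and its determinant is $\prod[v_A,v_B]=\mu_\Gamma$.
Hence, for every general $\theta$,
\[
\deg(\Lambda)=\sum_{\Gamma\text{ planar}:\ \theta\in C_\Gamma}\sgn(\mu_\Gamma).
\]
By \eqref{eq:feynman} and Lemma \ref{lem:schwinger}, $\cA_v^{\mathrm{YM}}$ is $(2\pi)^{-2}$ times the Fourier transform of the right-hand side.
That function is the constant $\deg(\Lambda)$, and the proposition follows.
\end{proof}

\begin{remark}
If all the $v_i$ lie in $2\Z^2$, then $\cM_v^+\subset\cG_v$ by \eqref{eq:b}.
Fix a general point of $\TT_{>0}$.
The single-minus graviton amplitude counts all points of the gravituhedron above it.
The gluon amplitude counts those in the real cell $\cM_v^+$, with signs.
By Proposition \ref{prop:jacobian}, these signs are the signs of the MHV amplitude, up to one overall choice.
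\end{remark}

\end{document}
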